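\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Av}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Long-range order in random-field vector models]
{Long-range order in random-field vector models with power-law interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the classical $O(N)$ model on $\Z^d$ with couplings
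$|x-y|^{-d-\alpha}$ remains ordered in a weak quenched random field if
$0<\alpha<\min\{1,d/2\}$. In one and two dimensions this is the whole range in
which the Imry--Ma argument predicts the breaking of a continuous symmetry. The
proof combines a bracketing of the free energy on a hierarchy of clusters with a
large-deviation estimate.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Whether a ferromagnet stays ordered in a weak random magnetic field is a basic
question about disordered systems. Imry and Ma \cite{IM} proposed to decide it by
comparing two energies. Turning the spins in a cube of side $L$ gains an amount of
order $L^{d/2}$ from the field, and it costs exchange energy. For vector spins
with short-range interaction the cost is of order $L^{d-2}$, so order is expected
for $d>4$. For couplings $|x-y|^{-d-\alpha}$ with $0<\alpha<2$ the cost is of
order $L^{d-\alpha}$, and order is expected for $\alpha<d/2$, see also \cite{Br}.
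Both conditions say that the spectral dimension $d_s=2d/\min\{\alpha,2\}$ of the
couplings exceeds $4$.

The negative half of this prediction goes back to Aizenman and Wehr \cite{AW}, and
Dario, Harel and Peled \cite{DHP} gave quantitative versions. The positive half is
well understood for Ising spins. Imbrie \cite{I} and Bricmont and Kupiainen
\cite{BK} treated the nearest-neighbour model in $d\ge3$. Ding and Zhuang
\cite{DZ} found a short proof, and Ding, Liu and Xia \cite{DLX} reached all
temperatures below the critical one. For long-range Ising models, order at
sufficiently low temperature was proved by Cassandro, Orlandi and Picco \cite{COP}
for some exponents in $d=1$, by Affonso, Bissacot and Maia \cite{ABM} in $d\ge3$,
and by Ding, Huang and Maia \cite{DHM} throughout the range $\alpha<d/2$ in
$d=1,2$. These proofs use contours and hence the discreteness of the spins.

For vector spins without disorder, long-range order follows from reflection
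positivity \cite{FSS,FILS}, but a random field destroys this property. Garban and
Spencer \cite{GS} obtained order for special random couplings, on the Nishimori
line. Crawford \cite{C} obtained it for the $XY$ model in a uniaxial random field,
where the symmetry to be broken is discrete. We are not aware of an earlier proof
of order for vector spins in an isotropic random field, for any summable
translation-invariant interaction on $\Z^d$.

In this paper we give such a proof for $0<\alpha<\min\{1,d/2\}$, in every dimension
and for any number of spin components. This settles the Imry--Ma prediction for
vector models with power-law couplings in $d=1$ and $d=2$. The disorder may be any
i.i.d.\ single-site potential with a finite second moment, so random anisotropies
are included and no symmetry of its law is required. For Ising spins, and for
these exponents, we extend the results of \cite{COP,ABM,DHM} to all temperatures
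below the critical one. Our method does not cover $\alpha\ge1$. In particular, it
does not decide the nearest-neighbour problem in $d\ge5$.

The hierarchy of clusters is taken from the work of Kuttruf and M\"uller \cite{KM} on Lifshits
tails for a random perturbation of the hierarchical Laplacian, an operator which
goes back to Dyson \cite{D}. They enclose the integrated density of states between
two quantities built from independent clusters, apply a large-deviation bound in
one cluster, and match the rank of the cluster to the energy in question. Our
argument for a quenched free energy has a similar outline. Since our interaction is not hierarchical,
the clusters still communicate, through coarse magnetisation profiles in the manner
of Lebowitz and Penrose \cite{LP}. The large-deviation bound replaces the random
free energy of each profile by its mean; concentration of free energies entered
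the random-field problem in \cite{FFS}. The resulting variational problem is
non-random, and \emph{it is reflection positive although the Gibbs measure is not}.
Reflection positivity has been applied to variational problems before, for example
in \cite{GLL}.

Sect.~\ref{model} introduces the model and states the main result,
Theorem~\ref{main}. The bracketing is established in Sect.~\ref{bracket} and
applied in Sect.~\ref{proofs}. The appendix supplies proofs of two known facts,
including the absence of order for $\alpha\ge d/2$, in the form in which we use
them.

\section{Model and result}\label{model}

Fix $d,N\in\mathbb N$ and $\alpha>0$. We work on the torus
$\Lambda:=(\Z/2^n\Z)^d$, $n\in\mathbb N$, with the periodised couplings
\begin{equation}
 J(x):=\sum_{z\in\Z^d\setminus\{0\}:\ z\equiv x}|z|^{-d-\alpha},
 \qquad x\in\Lambda .
\end{equation}
For $u,v\colon\Lambda\to\R^N$ we set
\begin{equation}\label{form}
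 \cE(u,v):=\frac14\sum_{x,y\in\Lambda}J(x-y)\,(u_x-u_y)\cdot(v_x-v_y),
 \qquad \cE(u):=\cE(u,u).
\end{equation}
A spin configuration $\sigma$ assigns a unit vector $\sigma_x\in S^{N-1}$ to every
site, and $\dd\sigma$ denotes the product of the uniform probability measures on
$S^{N-1}$. The Hamiltonian with disorder strength $\eps\ge0$ is
\begin{equation}\label{ham}
 H(\sigma):=\cE(\sigma)+\eps\sum_{x\in\Lambda}V_x(\sigma_x).
\end{equation}
Up to a constant, the first term is the usual ferromagnetic energy
$-\sum_{\{x,y\}}J(x-y)\,\sigma_x\cdot\sigma_y$. The $V_x$ are independent and
identically distributed (i.i.d.) random continuous functions on $S^{N-1}$. Writing
$\|\cdot\|$ for the supremum norm and $\EE$ for the disorder average, we assume
only that
\begin{equation}\label{moment}
 \EE\|V_0\|^2\le1 .
\end{equation}
The main example is the \emph{Gaussian random field}
\begin{equation}\label{gauss}
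 V_x(\sigma_x)=-N^{-1/2}\,\eta_x\cdot\sigma_x
\end{equation}
with independent standard Gaussian vectors $\eta_x\in\R^N$. The Gibbs expectation
at inverse temperature $\beta\in\,]0,\infty[$, with weight
$\e^{-\beta H}\dd\sigma$, is denoted by $\langle\cdot\rangle$. Constants $C,c>0$
depend only on $d$, $N$ and $\alpha$, and may change from line to line.

There are two customary ways to measure order. The first uses the mean spin
$M:=|\Lambda|^{-1}\sum_x\sigma_x$ and the \emph{long-range order parameter}
\begin{equation}
 q(\beta,\eps):=\liminf_{n\to\infty}\EE\langle|M|^2\rangle .
\end{equation}
The second uses the pressure in an additional uniform field $h\in\R^N$,
\begin{equation}
 p_\Lambda(h):=\frac1{\beta|\Lambda|}
 \ln\int\e^{-\beta H+\beta|\Lambda|\,h\cdot M}\,\dd\sigma .
\end{equation}
They are related by the following standard lemma, see \cite{AW,Gr} and the appendix.

\begin{lemma}\label{pressure}
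As $n\to\infty$, $p_\Lambda(h)$ converges in $L^1$ to a non-random convex function
$p(h)$. The pressure of a cube of side $2^n$ with free boundary conditions has the
same limit. Let $\partial p(0)$ be the subdifferential of $p$ at $0$. Then the
\emph{spontaneous magnetisation}
$m^*(\beta,\eps):=\max\{|m|:m\in\partial p(0)\}$ satisfies
\begin{equation}\label{griffiths}
 q(\beta,\eps)\le m^*(\beta,\eps)^2 .
\end{equation}
\end{lemma}

For the field \eqref{gauss} the function $p$ is radial, and $\partial p(0)$ is the
ball of radius $m^*$. Thus $m^*>0$ means that an infinitesimal uniform field in any
direction produces a macroscopic magnetisation in that direction.

Finally, let $m_-(\beta)$ be the infimum of $|\mu(\sigma_0)|$ over all
translation-ergodic Gibbs measures $\mu$ of the pure model, $\eps=0$, on $\Z^d$.
Our main result is

\begin{theorem}\label{main}
Let $0<\alpha<\min\{1,d/2\}$, assume \eqref{moment} and put
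$\tau:=\eps+\beta^{-1}$.
\begin{enumerate}
\item[(a)] If $\tau\le1/2$, then for every $n\in\mathbb N$
\begin{equation}\label{lro}
 \EE\langle|M|^2\rangle\ge1-C\,\tau^{\theta}\,|\ln\tau|,
 \qquad \theta:=(1-\alpha)\Big(1-\frac{2\alpha}d\Big)>0 .
\end{equation}
\item[(b)] For every $\beta>0$ we have
$\liminf_{\eps\searrow0}q(\beta,\eps)\ge m_-(\beta)^2$.
\item[(c)] If $\tau$ is sufficiently small, then $p$ is not differentiable at some
$h_c\in\R^N$. One can take $h_c=0$ if $V_0$ and $V_0(-\,\cdot\,)$ have the same law.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{sharp}
Let $d\in\{1,2\}$, $N\ge2$ and $\alpha>0$, and consider the Gaussian random field
\eqref{gauss}. If $\alpha<d/2$, then $q(\beta,\eps)>0$ and $m^*(\beta,\eps)>0$ for
all sufficiently small $\eps$ and $\beta^{-1}$. If $\alpha\ge d/2$, then both
quantities vanish for all $\eps>0$ and $\beta>0$.
\end{corollary}

The second half of the corollary is the rounding effect of Aizenman and Wehr.

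\begin{remark}
For $N=1$, Raoufi \cite{R} proved that every translation-invariant Gibbs measure of
the pure model is a mixture of the plus and the minus state. Hence $m_-(\beta)>0$
for all $\beta$ above the critical value $\beta_c$ of the pure model. By part (b),
order survives weak disorder at every $\beta>\beta_c$.
\end{remark}

Theorem~\ref{main} rests on an estimate which holds at all temperatures and all
disorder strengths. To state it, we equip $\Lambda$ with a hierarchical structure.
For $0\le r\le n$, the \emph{clusters of rank $r$} are the cubes
$2^rj+\{0,\dots,2^r-1\}^d$, $j\in\Z^d$, and $Q_r(x)$ is the one containing $x$. As
in \cite{KM}, the cluster averaging operators are
\begin{equation}
 (\Av_ru)_x:=\frac1{|Q_r(x)|}\sum_{y\in Q_r(x)}u_y .
\end{equation}
They form a decreasing family of orthogonal projections. Therefore the numbers
\begin{equation}
 q_r:=\frac1{|\Lambda|}\sum_{x\in\Lambda}\EE\big\langle|(\Av_r\sigma)_x|^2\big\rangle ,
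\end{equation}
whose dependence on $n$, $\beta$ and $\eps$ we suppress, decrease from $q_0=1$ to
$q_n=\EE\langle|M|^2\rangle$.

\begin{theorem}\label{increments}
Let $0<\alpha<\min\{1,d/2\}$ and assume \eqref{moment}. For all $\beta>0$,
$\eps\ge0$ and $0\le r\le n$,
\begin{equation}\label{inc}
 q_r-q_n\le C\,(1+\eps+\beta^{-1})\,(1+r)\,2^{-\gamma r},
 \qquad \gamma:=\frac{(1-\alpha)(d-2\alpha)}{d+2-2\alpha}>0 .
\end{equation}
\end{theorem}

Thus order on one sufficiently large finite scale implies order on all scales. Both
theorems and the corollary are proved in Sect.~\ref{proofs}.

\begin{remark}\label{strategy}
The two conditions on $\alpha$ arise as follows. A misalignment of neighbouring
clusters of side $L=2^r$ costs an energy $L^{-\alpha}$ per site, and the bracketing
has to be more precise than that. We describe a cluster by its averages over
subclusters of side $\ell\le L$. This determines the interaction between clusters
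up to $\ell^{1-\alpha}/L$ per site. The free energy of a cluster fluctuates by about
$\ell^{-d/2}$ per site, uniformly in the prescribed averages. For $\ell$ slightly
smaller than $L$, the first error is negligible if $\alpha<1$ and the second if
$\alpha<d/2$. Equating the two errors gives the exponent $\gamma$.
\end{remark}

\section{Dirichlet--Neumann bracketing}\label{bracket}

In this section we assume $0<\alpha<1$ and fix ranks $0\le s\le r<n$. We write
$L:=2^r$ and $\ell:=2^s$. The letter $Q$ always denotes a cluster of rank $r$, and
$x\nsim y$ means that $x$ and $y$ lie in different clusters of rank $r$.

Let $\cE_Q$ be the part of the sum \eqref{form} with $x,y\in Q$. The \emph{Neumann
restrictions} $H_Q(\sigma):=\cE_Q(\sigma)+\eps\sum_{x\in Q}V_x(\sigma_x)$ are
independent for different $Q$, and
\begin{equation}\label{split}
 H(\sigma)=\sum_QH_Q(\sigma)+\cI(\sigma),\qquad
 \cI(u):=\frac12\sum_{x\nsim y}J(x-y)\,(1-u_x\cdot u_y).
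\end{equation}
We will compare $H$ with $H-W_t$, where $t\in[0,1]$ and
\begin{equation}\label{Wdef}
 W_t(u):=\cE(u)-\cE(u-t\Av_ru)=2t\,\cE(u,\Av_ru)-t^2\,\cE(\Av_ru).
\end{equation}
If $\cE$ were the Dirichlet form of a hierarchical Laplacian, then $H-W_1$ would be
a sum of independent cluster terms, just like the decoupled operators in \cite{KM}.
For our couplings an interaction remains, but it only involves the following coarse
variables.

\begin{definition}
The \emph{profile} $[\sigma]$ of a spin configuration is obtained from
$\Av_s\sigma$ by rounding every component down to a multiple of $1/L$. Let $\cP_Q$
be the set of functions $u\colon Q\to\R^N$ for which
$\{\sigma\in(S^{N-1})^Q:[\sigma]=u\}$ has positive measure. For $u\in\cP_Q$ we set
\begin{equation}
 F_Q(u):=-\frac1\beta\ln\int_{[\sigma]=u}\e^{-\beta H_Q(\sigma)}\,\dd\sigma,
 \qquad f_Q(u):=\EE F_Q(u).
\end{equation}
On $\cP:=\prod_Q\cP_Q$, viewed as a set of functions on $\Lambda$, we define the
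non-random functional
\begin{equation}
 \cF(u):=\sum_Qf_Q(u|_Q)+\cI(u).
\end{equation}
\end{definition}

A profile is constant on clusters of rank $s$, and each of its components takes at
most $2L+1$ values. Hence
\begin{equation}\label{count}
 |\cP_Q|\le\e^\kappa,\qquad \kappa:=N(L/\ell)^d\ln(3L)\ge1 .
\end{equation}

\begin{lemma}[Decoupling]\label{decouple}
For every spin configuration $\sigma$ and every $t\in[0,1]$,
\begin{equation}\label{Rdef}
 \big|\cI(\sigma)-\cI([\sigma])\big|+\big|W_t(\sigma)-W_t([\sigma])\big|
 \le R:=C\,|\Lambda|\,\frac{\ell^{1-\alpha}}L .
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar J(x,y)$ be the average of $J(x'-y')$ over
$(x',y')\in Q_s(x)\times Q_s(y)$. We claim that
\begin{equation}\label{kernel}
 \sum_{x\nsim y}J(x-y)\le C|\Lambda|L^{-\alpha},\qquad
 \sum_{x\nsim y}\big|J(x-y)-\bar J(x,y)\big|\le C|\Lambda|\frac{\ell^{1-\alpha}}L .
\end{equation}
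To see this, we undo the periodisation and sum over pairs $(x,x+z)$ in $\Z^d$, with
$x$ in a fundamental domain. For given $z$, the two points lie in different dyadic
cubes of side $L$ for a fraction at most $\min\{1,d|z|/L\}$ of all $x$. As
$0<\alpha<1$, this gives the first bound.

For the second, call a pair close if the dyadic cubes of side $\ell$ containing its
points have distance at most $\ell$ in the maximum norm. Close pairs satisfy
$|z|\le C\ell$, and $|z|^{-d-\alpha}$ has the same sum over them as its average
has. All other pairs satisfy $|z|>\ell$, and for them $|z|^{-d-\alpha}$ differs
from its average by at most $C\ell|z|^{-d-\alpha-1}$. So the second sum in
\eqref{kernel} is at most
\[
 \frac{C|\Lambda|}L\bigg(\sum_{0<|z|\le C\ell}|z|^{1-d-\alpha}
 +\ell\sum_{|z|>\ell}|z|^{-d-\alpha}\bigg)\le C|\Lambda|\frac{\ell^{1-\alpha}}L .
\]

If $g$ is constant on clusters of rank $r$, then
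\begin{equation}\label{mixed}
 \cE(u,g)=\frac12\sum_{x\nsim y}J(x-y)\,u_x\cdot(g_x-g_y).
\end{equation}
In \eqref{mixed} and in $\cI(u)$, replacing $J$ by $\bar J$ has the same effect as
replacing $u$ by $\Av_su$. Since $\Av_r\Av_s=\Av_r$, the second bound in
\eqref{kernel} shows that $\cI$ and $W_t$ change by at most
$C|\Lambda|\ell^{1-\alpha}/L$ when $\sigma$ is replaced by $\Av_s\sigma$. Rounding
moves the values of $\Av_s\sigma$ and of its rank-$r$ averages by at most
$\sqrt N/L$. By \eqref{mixed} and the first bound in \eqref{kernel}, this causes a
further change of at most $C|\Lambda|L^{-1-\alpha}$.
\end{proof}

Next we show that subtracting $W_t$ does not lower the minimum of $\cF$. The
argument is the zero-temperature form of Gaussian domination \cite{FSS,DLS,FILS}.

\begin{lemma}\label{domination}
For all $u\in\cP$ and $t\in[0,1]$ we have $\cF(u)-W_t(u)\ge\min_{\cP}\cF$.
\end{lemma}

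\begin{proof}
Let $\vartheta$ be the reflection of $\Lambda$ in a coordinate hyperplane which
passes midway between two layers of clusters of rank $r$. Since $r<n$, the
antipodal hyperplane also passes between such layers. The two hyperplanes divide
$\Lambda$ into halves $\Lambda_+$ and $\Lambda_-=\vartheta\Lambda_+$, and
$\vartheta$ permutes the clusters of rank $r$, as well as those of rank $s$.

The kernel $J(x-\vartheta y)$, $x,y\in\Lambda_+$, is positive semi-definite
\cite{FILS}. We recall the reason, for a reflection of the first coordinate. By
scaling, $|z|^{-d-\alpha}$ is a superposition of the kernels of
$(-\Delta+m^2)^{-1}$ on $\R^d$. Explicitly, for $z=(z_1,z')$ with $z_1\ne0$,
\[
 |z|^{-d-\alpha}=c\int_0^\infty\!\dd m\;m^{1+\alpha}\int_{\R^{d-1}}\!\dd k\;
 \frac{\e^{\mathrm ik\cdot z'-E|z_1|}}{E},\qquad E:=\sqrt{|k|^2+m^2}.
\]
Measure $x_1,y_1\in\,]0,D[$ from the hyperplane, where $D:=2^{n-1}$. Then
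\[
 \sum_{j\in\Z}\e^{-E|x_1+y_1+2Dj|}
 =\frac{\e^{-Ex_1}\e^{-Ey_1}+\e^{-E(D-x_1)}\e^{-E(D-y_1)}}{1-\e^{-2DE}}
\]
is a positive semi-definite kernel, and so is $\e^{\mathrm ik\cdot(x'-y')}$.
Periodising the resulting summable kernel in $x'-y'$ preserves this property.

Given $v\colon\Lambda\to\R^N$, let $v^\pm$ be the $\vartheta$-symmetric function
which agrees with $v$ on $\Lambda_\pm$. Expanding the squares, we find
\begin{equation}\label{rp}
 \cE(v)-\frac{\cE(v^+)+\cE(v^-)}2
 =\frac12\sum_{x,y\in\Lambda_+}J(x-\vartheta y)\,
 (v_x-v_{\vartheta x})\cdot(v_y-v_{\vartheta y})\ge0 .
\end{equation}
For $u\in\cP$ and $g$ constant on clusters of rank $r$, put
$\cG(u,g):=\cF(u)-\cE(u)+\cE(u-g)$. The difference
\[
 \cF(u)-\cE(u)=\sum_Q\bigg(f_Q(u|_Q)-\cE_Q(u)
 +\frac12\sum_{x\in Q,\;y\notin Q}J(x-y)\,(1-|u_x|^2)\bigg)
\]
is a sum of one-cluster terms. The reflection maps $\cP_Q$ onto
$\cP_{\vartheta Q}$, and it maps the term of $Q$ to that of $\vartheta Q$. Here it
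is essential that $f_Q$ is an \emph{average} over i.i.d.\ potentials. Together with
\eqref{rp}, this gives $u^\pm\in\cP$ and
\begin{equation}\label{reflect}
 \cG(u,g)\ge\tfrac12\cG(u^+,g^+)+\tfrac12\cG(u^-,g^-).
\end{equation}

Fix a finite non-empty set $A\subset\R^N$ and minimise $\cG$ over the finitely many
pairs $(u,g)$ in which $g$ takes its values in $A$. Among the minimisers, choose one
with the least number $b(g)$ of nearest-neighbour bonds across which $g$ jumps.
Suppose that $b(g)>0$. A jump can only occur between clusters of rank $r$, so we may
choose $\vartheta$ such that its hyperplane cuts a bond with a jump. By
\eqref{reflect}, both pairs $(u^\pm,g^\pm)$ are minimisers. But
$b(g^+)+b(g^-)<2b(g)$, a contradiction. Hence $g$ is constant, and the minimum
equals $\min_\cP\cF$. As $A$ was arbitrary, $\cG(u,g)\ge\min_\cP\cF$ holds for all
pairs. It remains to take $g=t\Av_ru$.
\end{proof}

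The price for replacing $F_Q$ by $f_Q$ is controlled by

\begin{lemma}[Large deviations]\label{deviation}
The random variable $X_Q:=\max_{u\in\cP_Q}|F_Q(u)-f_Q(u)|$ satisfies
$\EE X_Q\le8\,\eps\sqrt{\kappa|Q|}$.
\end{lemma}

\begin{proof}
We may assume $\eps>0$. If one potential $V_x$ is replaced by another function
$\tilde V_x$, then every $F_Q(u)$ changes by at most $\eps\|V_x-\tilde V_x\|$. Put
$K:=\sqrt{|Q|/\kappa}$, and replace $V_x$ by $0$ whenever $\|V_x\|>K$. By
\eqref{moment}, this changes $\EE X_Q$ by at most
$2\eps|Q|/K=2\eps\sqrt{\kappa|Q|}$. From now on we have $\|V_x\|\le K$.

Fix $u$ and reveal the potentials in $Q$ one at a time. Let $Y$ be the conditional
expectation of $F_Q(u)/\eps$ just after $V_x$ has been revealed, and let $\tilde Y$
be the same quantity with $V_x$ replaced by an independent copy $\tilde V_x$. Given
the earlier potentials, $Y-\tilde Y$ is symmetrically distributed, and
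$|Y-\tilde Y|\le\|V_x-\tilde V_x\|\le2K$. Its average over $\tilde V_x$ is the
martingale increment $D_x$. Jensen's inequality and the bound $\cosh a\le1+a^2$ for
$|a|\le2$ give
\[
 \EE\big[\e^{\pm D_x/K}\,\big|\,\text{earlier potentials}\big]
 \le\EE\cosh\big(\|V_x-\tilde V_x\|/K\big)\le1+4K^{-2}.
\]
Consequently $\EE\exp\{\pm(F_Q(u)-f_Q(u))/(\eps K)\}\le\e^{4|Q|/K^2}=\e^{4\kappa}$.
We sum over both signs and over $u$, and use \eqref{count}. This yields
\[
 \EE X_Q\le\eps K\ln\EE\,\e^{X_Q/(\eps K)}\le\eps K\ln(2\e^{5\kappa})
 \le6\,\eps\sqrt{\kappa|Q|}. \qedhere
\]
\end{proof}

We can now enclose the free energy
\begin{equation}
 \Phi_t:=-\frac1\beta\ln\int\e^{-\beta(H-W_t)}\,\dd\sigma .
\end{equation}
The upper bound is of Dirichlet type: every cluster is forced to take a prescribed,
non-random profile. The lower bound is of Neumann type: the clusters may choose
their profiles after seeing the disorder.

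\begin{lemma}[Dirichlet--Neumann bracketing]\label{sandwich}
For every $t\in[0,1]$,
\begin{equation}\label{sandwich-eq}
 \EE\Phi_0\le\min_\cP\cF+C|\Lambda|\delta
 \qquad\text{and}\qquad
 \EE\Phi_t\ge\min_\cP\cF-C|\Lambda|\delta,
\end{equation}
where
\begin{equation}\label{delta}
 \delta:=\frac{\ell^{1-\alpha}}L+\eps\Big(\frac{\ln(3L)}{\ell^d}\Big)^{1/2}
 +\frac{\ln(3L)}{\beta\,\ell^d}.
\end{equation}
\end{lemma}

\begin{proof}
For $u\in\cP$, the set $\{[\sigma]=u\}$ is a product over the clusters. Thus
\eqref{split} and Lemma~\ref{decouple} imply
\begin{equation}\label{oneprofile}
 \bigg|-\frac1\beta\ln\int_{[\sigma]=u}\e^{-\beta(H-W_t)}\,\dd\sigma
 -\Big(\sum_QF_Q(u|_Q)+\cI(u)-W_t(u)\Big)\bigg|\le R .
\end{equation}
For the first inequality in \eqref{sandwich-eq}, we set $t=0$, restrict the integral
in $\Phi_0$ to a non-random minimiser $u$ of $\cF$ and take the expectation.

For the second, note that the expression in parentheses in \eqref{oneprofile} is at
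least $\min_\cP\cF-\sum_QX_Q$ by Lemma~\ref{domination}. Up to a null set, the
configuration space is the union of the sets $\{[\sigma]=u\}$, $u\in\cP$, and there
are at most $\e^{\kappa|\Lambda|/L^d}$ of them. Therefore
\[
 \Phi_t\ge\min_\cP\cF-\sum_QX_Q-R-\frac{\kappa|\Lambda|}{\beta L^d}.
\]
Now we apply Lemma~\ref{deviation} and insert $\kappa/L^d=N\ln(3L)/\ell^d$.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{increments}}\label{proofs}

The bracketing bounds the expectation of $W_t$. To convert this into a bound on
$q_r-q_{r+1}$, we use that the disorder-averaged Gibbs measure is invariant under
all translations of $\Lambda$. Let $k$ run over the dual torus, represented in
$]-\pi,\pi]^d$, and put $e_k(x):=\e^{\mathrm ik\cdot x}$. There are weights
$\nu(k)\ge0$ with sum $1$ such that
$\EE\langle\sigma_x\cdot\sigma_y\rangle=\sum_k\nu(k)\,e_k(x-y)$. We extend our
quadratic forms to Hermitian forms on complex scalar functions and obtain
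\begin{equation}\label{fourier}
\begin{gathered}
 \EE\langle W_t\rangle=\sum_k\nu(k)W_t(e_k),\qquad
 q_r=\sum_k\nu(k)w_r(k),\\
 \EE\langle\cE\rangle=|\Lambda|\sum_k\nu(k)\lambda(k).
\end{gathered}
\end{equation}
Here $w_r(k):=|(\Av_re_k)_0|^2$, and
\begin{equation}\label{symbol}
 \lambda(k):=\frac12\sum_{z\in\Z^d\setminus\{0\}}\frac{1-\cos(k\cdot z)}{|z|^{d+\alpha}}
 \ge c\,|k|^\alpha .
\end{equation}
For small $k$, the last bound follows by keeping only the terms with
$|z|\le2/|k|$ and $k\cdot z\ge1$. For the other $k$ the terms with $|z|=1$ suffice.

\begin{lemma}\label{planewave}
Let $0<\alpha<1$. There is $t\in\,]0,1]$, depending only on $d$ and $\alpha$, such
that for $0\le r<n$
\begin{equation}
 q_r-q_{r+1}\le C\,\frac{2^{\alpha r}}{|\Lambda|}\,
 \min\big\{\EE\langle W_t\rangle,\ \EE\langle\cE\rangle\big\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $L=2^r$. Since $w_{r+1}(k)=w_r(k)\prod_{i=1}^d\cos^2(Lk_i/2)$, we have
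\begin{equation}\label{wdiff}
 w_r(k)-w_{r+1}(k)\le w_r(k)\min\{1,|Lk|^2\}\le CL^\alpha\lambda(k)\,w_r(k).
\end{equation}
As $w_r\le1$, the bound in terms of $\cE$ follows from \eqref{fourier}.

The plane waves diagonalise $\cE$, so
$\cE(e_k,\Av_re_k)=|\Lambda|\lambda(k)w_r(k)$. For $x\in\Z^d$, let $a(x)$ be the
lowest corner of the dyadic cube of side $L$ containing $x$. Then
\[
 \cE(\Av_re_k)=\frac{w_r(k)}4\sum_{x}\sum_{z\ne0}|z|^{-d-\alpha}\,
 \big|\e^{\mathrm ik\cdot(a(x+z)-a(x))}-1\big|^2,
\]
where $x$ runs over a fundamental domain. If $|z|\le L$, then $a(x+z)-a(x)$ has
length at most $CL$, and it vanishes except for a fraction $d|z|/L$ of all $x$. If
$|z|>L$, its length is at most $C|z|$. The double sum is therefore bounded by
\[
 C|\Lambda|\Big(L^{-\alpha}\min\{1,|Lk|^2\}
 +\sum_{|z|>L}|z|^{-d-\alpha}\min\{1,|k|^2|z|^2\}\Big)\le C|\Lambda||k|^\alpha .
\]
By \eqref{symbol}, we get $\cE(\Av_re_k)\le C_1|\Lambda|\lambda(k)w_r(k)$ with some
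$C_1\ge1$. For $t:=1/C_1$, definition \eqref{Wdef} now gives
$W_t(e_k)\ge t|\Lambda|\lambda(k)w_r(k)$. Together with \eqref{fourier} and
\eqref{wdiff}, this proves the bound in terms of $W_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{increments}]
Let $0\le r<n$, and take $t$ from Lemma~\ref{planewave}. Jensen's inequality gives
$\langle W_t\rangle\le\beta^{-1}\ln\langle\e^{\beta W_t}\rangle=\Phi_0-\Phi_t$. In
the expectation of this difference, the unknown quantity $\min_\cP\cF$ of
Lemma~\ref{sandwich} cancels. Hence
\begin{equation}\label{onestep}
 q_r-q_{r+1}\le CL^\alpha\delta
\end{equation}
for every choice of the rank $s\le r$ in \eqref{delta}. As suggested by
Remark~\ref{strategy}, we take
\[
 s:=\Big\lfloor\frac{2r}{d+2-2\alpha}\Big\rfloor,
\]
which is at most $r$ because $2\alpha<d$. Then $\ell^{1-\alpha}/L$, $\ell^{-d/2}$
and $\ell^{-d}$ are all bounded by $CL^{-d/(d+2-2\alpha)}=CL^{-\alpha-\gamma}$. Thus
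\eqref{onestep} becomes
\[
 q_r-q_{r+1}\le C(1+\eps+\beta^{-1})(1+r)\,2^{-\gamma r}.
\]
Summing over the ranks from $r$ to $n-1$ gives \eqref{inc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(a)\quad\emph{Low temperature.}\quad
We have $\beta\ge2$. Given $h\in\R^N$, write $h=|h|v$ with a unit vector $v$, and
restrict every spin to the cap $|\sigma_x-v|\le\beta^{-1/2}$. The cap has measure at
least $c\beta^{-N/2}$. On the restricted configurations we have
$\cE\le C|\Lambda|/\beta$ and $v\cdot\sigma_x\ge1/2$. Therefore
\begin{equation}\label{cap}
 p_\Lambda(h)\ge\frac{|h|}2-C\,\frac{\ln\beta}\beta
 -\frac{\eps}{|\Lambda|}\sum_x\|V_x\| .
\end{equation}
By Jensen's inequality,
\[
 \langle\cE\rangle\le\frac1\beta\ln\langle\e^{\beta\cE}\rangle
 \le\eps\sum_x\|V_x\|-|\Lambda|\,p_\Lambda(0).
\]
With \eqref{cap} and \eqref{moment} this yields
$\EE\langle\cE\rangle\le C|\Lambda|\,\tau|\ln\tau|$. Given any $r\in\mathbb N_0$, we
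estimate the increments of rank below $r$ by Lemma~\ref{planewave} and the remaining
ones, if there are any, by Theorem~\ref{increments}. The result is
\[
 1-q_n\le C\,2^{\alpha r}\,\tau|\ln\tau|+C(1+r)\,2^{-\gamma r}.
\]
We choose $r$ such that $2^r\le\tau^{-1/(\alpha+\gamma)}<2^{r+1}$. Since
$\gamma/(\alpha+\gamma)=\theta$, we arrive at \eqref{lro}.

(b)\quad\emph{Weak disorder at fixed temperature.}\quad
Choose $\eps_j\searrow0$ and $n_j\to\infty$ such that $\EE\langle|M|^2\rangle$ tends
to $\underline q:=\liminf_{\eps\searrow0}q(\beta,\eps)$. We regard the
disorder-averaged Gibbs measures as measures on periodic configurations on $\Z^d$.
By compactness, a subsequence converges weakly to a translation-invariant measure
$\mu$.

This limit is a Gibbs measure of the pure model. Indeed, let $A\subset\Z^d$ be
finite, let $\varphi$ be a continuous local function, and let $\Gamma_A\varphi$ be
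its expectation in the pure model on $A$, as a function of the spins outside $A$.
This function is continuous because the couplings are summable. On the torus, the
conditional Hamiltonian in $A$ differs from the pure one, uniformly in the spins, by
at most $\eps_j\sum_{x\in A}\|V_x\|+o(1)$. The term $o(1)$ accounts for the
periodic copies of $A$. Hence $\EE\langle\varphi-\Gamma_A\varphi\rangle\to0$, and
$\mu(\varphi)=\mu(\Gamma_A\varphi)$.

The ergodic components of a translation-invariant Gibbs measure are again Gibbs
measures \cite[Ch.~14]{Ge}. Applying Jensen's inequality to each of them, we see
that along the subsequence, for fixed $r$,
\[
 \lim q_r=\mu\big(|(\Av_r\sigma)_0|^2\big)\ge m_-(\beta)^2 .
\]
Theorem~\ref{increments} gives
$\underline q\ge m_-(\beta)^2-C(1+\beta^{-1})(1+r)2^{-\gamma r}$, and we let
$r\to\infty$.

(c)\quad\emph{First-order transition.}\quad
We have $p(0)\le\eps$, while \eqref{cap} gives $p(h)\ge|h|/2-C\tau|\ln\tau|$. So $p$
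attains its minimum at some $h_c$ with $|h_c|\le C\tau|\ln\tau|$, and
$0\in\partial p(h_c)$. In the symmetric case $p$ is even, and we take $h_c=0$.

The model with the additional field $h_c$ is again of the form \eqref{ham},
\eqref{moment}, with disorder strength $\eps+|h_c|$. If $\tau$ is small, part (a)
shows that its long-range order parameter is at least $1/4$. By
Lemma~\ref{pressure}, the set $\partial p(h_c)$ then contains a vector of length at
least $1/2$. It also contains $0$, so $p$ is not differentiable at $h_c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sharp}]
For $d\le2$ we have $\min\{1,d/2\}=d/2$. The first assertion thus follows from
\eqref{lro} and \eqref{griffiths}. The second follows from Lemma~\ref{rounding}
below and \eqref{griffiths}.
\end{proof}

\appendix

\section{Pressure and rounding}

Nothing in this appendix is new. Inequality \eqref{griffiths} is an instance of an
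argument of Griffiths \cite{Gr}, and Lemma~\ref{rounding} follows the method of
Aizenman and Wehr \cite{AW}. We include the proofs so that the borderline
$\alpha=d/2$ is covered in our setting.

\begin{proof}[Proof of Lemma~\ref{pressure}]
Divide the torus, or a large dyadic cube, into cubes of side $L=2^r$ with free
boundary conditions. This changes the energy per site by at most
\begin{equation}\label{surface}
 C\sum_{z\ne0}|z|^{-d-\alpha}\min\{1,|z|/L\},
\end{equation}
which tends to $0$ as $L\to\infty$, for every $\alpha>0$. The pressures of the small
cubes are i.i.d.\ and integrable. So the law of large numbers gives the asserted
convergence.

Let $v$ be a unit vector and $\rho>0$. The one-sided derivative of $p$ at $0$ in
the direction $v$ is at most $m^*$. Thus there is $a>0$ with
$p(av)-p(0)<a(m^*+\rho)$. By Chebyshev's inequality, the Gibbs probability of the
event $v\cdot M\ge m^*+\rho$ is at most
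\[
 \exp\big\{\beta|\Lambda|\,\big[p_\Lambda(av)-p_\Lambda(0)-a(m^*+\rho)\big]\big\},
\]
and this tends to $0$ in probability. Using a sufficiently dense finite set of
directions, we conclude that the averaged Gibbs probability of $|M|\ge m^*+2\rho$
tends to $0$. Since $|M|\le1$ and $\rho$ is arbitrary, \eqref{griffiths} follows.
\end{proof}

\begin{lemma}\label{rounding}
Let $d\le3$, $N\ge2$ and $\alpha\ge d/2$. For the Gaussian random field
\eqref{gauss} we have $m^*(\beta,\eps)=0$ for all $\beta,\eps>0$.
\end{lemma}

\begin{proof}
Let $Q$ be a cluster of side $L\le2^{n-3}$, and let $v$ be the first unit vector of
$\R^N$. We add the uniform field $L^{-d}v$ to the Hamiltonian. In this proof
$\langle\cdot\rangle$ includes that field, and we write
\[
 \Psi(\eta):=|\Lambda|\,p_\Lambda(L^{-d}v),\qquad
 Y:=\frac1{|Q|}\sum_{x\in Q}\langle v\cdot\sigma_x\rangle .
\]

We first claim that $\EE|Y-m^*|\to0$ if $n\to\infty$ and then $L\to\infty$. By
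translation invariance and convexity,
$\EE Y\ge L^d\,\EE[p_\Lambda(L^{-d}v)-p_\Lambda(0)]$. Since $p$ is radial, the limit
of the right-hand side as $n\to\infty$ is at least $m^*$. On the other hand, let
$p_Q$ be the pressure of $Q$ with free boundary conditions, and let $a>0$. We use
Jensen's inequality and then decouple $Q$ from its complement at the cost
\eqref{surface} per site of $Q$. This gives
\[
 aY\le\frac1{\beta|Q|}\ln\big\langle\e^{\beta a\sum_{x\in Q}v\cdot\sigma_x}\big\rangle
 \le p_Q(av)-p_Q(0)+o(1)
\]
as $L\to\infty$, uniformly in $n$ and $\eta$. By Lemma~\ref{pressure}, the upper
limit of $\EE(Y-m^*)_+$ is at most $(p(av)-p(0))/a-m^*$, which tends to $0$ as
$a\searrow0$. The claim follows.

Next, choose $\chi\colon\Lambda\to[0,\pi]$ with Lipschitz constant $\pi/L$, equal
to $\pi$ on $Q$ and to $0$ at distance at least $L$ from $Q$. Let $U^\pm$ rotate the
first two components of the vector at $x$ by the angle $\pm\chi(x)$. Because
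$\alpha\ge d/2$ and $d/2<2$,
\begin{align*}
 \cE(U^+\sigma)+\cE(U^-\sigma)-2\cE(\sigma)
 &\le\sum_{x,y}J(x-y)\,\big(\chi(x)-\chi(y)\big)^2\\
 &\le CL^d\sum_{z\ne0}|z|^{-3d/2}\min\{1,|z|^2/L^2\}\le CL^{d/2}.
\end{align*}
The rotations change the energy in the uniform field by at most $C$. We substitute
$\sigma\mapsto U^\pm\sigma$ in the partition function with fields $U^\pm\eta$ and
apply Jensen's inequality. This gives, for every $\eta$,
\begin{equation}\label{twist}
 2\Psi(\eta)-\Psi(U^+\eta)-\Psi(U^-\eta)\le CL^{d/2}.
\end{equation}
The variable $\xi:=|Q|^{-1/2}\sum_{x\in Q}v\cdot\eta_x$ is standard Gaussian. The
maps $U^\pm$ preserve the law of $\eta$ and reverse the sign of $\xi$. Hence
\eqref{twist} shows that $\psi(b):=\EE[\Psi\,|\,\xi=b]$ satisfies
$\psi(b)-\psi(-b)\le CL^{d/2}$. Moreover,
$\psi'(b)=\eps N^{-1/2}L^{d/2}\,\EE[Y\,|\,\xi=b]$. Therefore
\[
 \int_{-B}^B\EE[Y\,|\,\xi=b]\,\dd b\le\frac C\eps\qquad\text{for every }B>0 .
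\]
The Gaussian density is bounded below on $[-B,B]$, so by the claim the left-hand
side converges to $2Bm^*$. As $B$ is arbitrary, $m^*=0$.
\end{proof}

\end{document}
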